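\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\ba}{\mathbf a}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathrm d}

\title[The end state of the charged Klein-Gordon instability]{The end state of the charged Klein-Gordon instability of De Sitter-Reissner-Nordstr\"om black holes without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
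We consider the Einstein-Maxwell-Klein-Gordon system with positive cosmological constant and a scalar field of small charge and mass. We prove, without symmetry assumptions, that every small perturbation of a subextremal De Sitter-Reissner-Nordstr\"om black hole exists globally and converges to a De Sitter-Kerr-Newman black hole. When the background carries the growing mode of Besset and H\"afner, all perturbations outside a thin cone make the black hole lose an amount of charge of order one, however small they are. The final charge is determined by an explicit integral. A massless field discharges a small black hole completely.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we follow a linearly unstable black hole through its instability to its final state, for the full Einstein equations and with no symmetry. The instability is that of a charged scalar field on the De Sitter-Reissner-Nordstr\"om spacetime. It was observed numerically in \cite{ZZPWA,KZ} and proved by Besset and H\"afner \cite{BH}: for a field of small charge $q$ and sufficiently small mass $m$, the zero resonance of the wave equation can move into the upper half plane. When $q$ is small compared with $m$, the field decays instead \cite{Be}. Besset and H\"afner point out that their mode should make the coupled system unstable. This raises the question of what the black hole then becomes.

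We answer this question for small $q$ and $m$. All small perturbations exist globally in a neighborhood of the exterior region and settle down to a De Sitter-Kerr-Newman solution (Theorem \ref{T1}). In the linearly stable case the limit is close to the initial black hole. In the unstable case the field typically grows to size one, and the black hole drifts a distance of order one along an explicit curve of parameters. A massive field then dies out, at a final charge given by an equal area rule (Theorem \ref{T2}). A massless field removes all the charge of a small black hole and leaves a De Sitter-Kerr spacetime with a nonzero constant field (Corollary \ref{C1}). Both behaviors were seen in the spherically symmetric simulations of He, Chen, Tian, Zhang and Zhang \cite{HCTZZ}.

The nonlinear stability of slowly rotating black holes with $\Lambda>0$ was proved by Hintz and Vasy \cite{HiVa1} in vacuum, see also \cite{Fa}, and by Hintz \cite{Hi1} for the Einstein-Maxwell system. It is remarked in \cite{Hi1} that a neutral scalar field can be added. For large angular momenta we refer to \cite{HPV}, and to \cite{Hi4,Sz} when $\Lambda=0$. In all these theorems the solution stays near one stationary spacetime. Quasi-stationary evolutions of black holes have been derived formally, for instance in \cite{GKT,BHMV}. We know of no earlier theorem which identifies the end state of a black hole instability outside symmetry.

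For $q=m=0$, the slowly rotating black holes with a constant scalar field form an attracting family of equilibria. We show that the solution stays near this family for all time and we compute its drift. Since the metric moves by order one, it cannot be treated as a decaying perturbation of a fixed background. We therefore prove an estimate at the trapped set which is uniform in time on slowly varying backgrounds. It adapts Dyatlov's argument \cite{Dy}; related nonstationary estimates are in \cite{Hi2,Hi3}. At low frequencies we use Hintz's mode stability theorem. As in \cite{HiVa1}, growing pure gauge modes are removed by finite dimensional gauge sources, but here these sources are chosen again at each step of a time iteration.

Section \ref{S2} introduces the stationary solutions and the discharge curve, and Section \ref{S3} contains the main results. We fix the gauge in Section \ref{S4}. High and low frequencies are treated in Sections \ref{S5} and \ref{S6}. The main theorems are proved in Section \ref{S7}.

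\section{The De Sitter-Kerr-Newman family}\label{S2}

We scale the cosmological constant to $\Lambda=3$ and use the signature $(-,+,+,+)$. Indices $i,j,l$ run from $0$ to $3$. Put $U=(g,A)$, $F=\dd A$, $D=\nabla-iqA$ and $T^F_{ij}=F_{il}F_j{}^l-\frac14g_{ij}F^2$. For $q\in\R$ and $m\ge0$, the equations are
\begin{equation}\label{EMKG}
\CE(U)=S,\qquad D^iD_i\phi=m^2\phi,
\end{equation}
where
\[
\CE(U)=\big({\rm Ric}(g)-3g-2T^F,\ \nabla^iF_{ij}\big),\qquad
S=\big(2{\rm Re}(D\phi\otimes\overline{D\phi})+m^2|\phi|^2g,\ -q\,{\rm Im}(\bar\phi D\phi)\big).
\]

\subsection{The discharge curve}
Let $M>0$ and $\mu(r)=1-2M/r+Q^2/r^2-r^2$. We call $(M,Q)$ \emph{subextremal} if the two largest real roots $r_-<r_+$ of $\mu$ are positive and simple. Then
\[
r^2\mu=(r-r_-)(r_+-r)p(r),\qquad p(r)=r^2+(r_-+r_+)r+r_-^2+r_-r_++r_+^2-1,
\]
and $p$ is positive and increasing on $[r_-,\infty)$. The function $\mu/r^2$ has exactly one critical point $r_p$ in $(r_-,r_+)$, a nondegenerate maximum. Define the following functions of $(M,Q)$:
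\begin{gather*}
\ts=\frac{r_++r_-}{r_+^2+r_-^2},\qquad \varkappa=\frac{r_-r_+(r_+-r_-)}{r_+^2+r_-^2},\qquad H=\frac{r_+^3-r_-^3}{3(r_+^2+r_-^2)},\\
G=\frac1{r_+^2+r_-^2}\int_{r_-}^{r_+}\frac{r^2(\ts r-1)^2-\varkappa^2}{r^2\mu}\,\dd r,\qquad \gamma=q^2Q^2G-m^2H.
\end{gather*}
Note that $\varkappa=r_--\ts r_-^2=\ts r_+^2-r_+$. The number $\gamma$ is the leading term of the growth rate found in \cite{BH}. We will see that the black hole and the amplitude $z$ of the field obey, to leading order,
\begin{equation}\label{ODE}
\p_tQ=-q^2\varkappa|z|^2Q,\qquad \p_tM=\ts Q\,\p_tQ,\qquad \p_tz=\gamma z.
\end{equation}
We fix subextremal parameters $(M_0,Q_0)$. Without loss of generality $Q_0\ge0$.

\begin{lemma}\label{Lcurve}
The solution of $\dd M/\dd Q=\ts Q$ through $(M_0,Q_0)$ exists and is subextremal for $0\le Q\le Q_0$. If $\Lambda M_0^2\le1/50$, then $G>0$ along it.
\end{lemma}
\begin{proof}
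Differentiating $\mu(r_\pm)=0$ gives
\[
\frac{\dd r_\pm}{\dd Q}=-\frac{2Q\,r_\mp}{(r_+^2+r_-^2)\,p(r_\pm)}.
\]
As $Q$ decreases, $r_-$, $r_+$ and $p(r_-)$ therefore increase. We have $r_+<1$, because $p(0)=-Q^2/(r_-r_+)\le0$. The derivative of $r_+-r_-$ is $\CO(r_+-r_-)$, so the horizons do not meet. This proves the first claim.

If $3M_0^2\le1/50$, then along the curve $\mu\ge1-2M_0/r-r^2>0$ on $[0.175,0.9]$. Any root below $r_-$ is less than $3M/2<0.175$. Hence $r_+>5.1\,r_-$. We now use the computation of \cite[Section 4]{BH}. With $k=(r_+-r_-)/(r_++r_-)$, the integrand of $G$ is $\ts^2(r+kr_-)(kr_+-r)/p(r)$. Since $p$ increases, its integral is at least
\[
\frac{\ts^2}{p(kr_+)}\int_{r_-}^{r_+}(r+kr_-)(kr_+-r)\,\dd r=\frac{\ts^2(r_+-r_-)(r_+^4+r_-^4-26r_+^2r_-^2)}{6p(kr_+)(r_++r_-)^2}>0.\qedhere
\]
\end{proof}

We denote this \emph{discharge curve} by $\mathcal D$. Let $\CK$ be a small compact neighborhood of $\mathcal D$ in the subextremal set. Near $\CK$ the equation $\dd M/\dd Q=\ts Q$ has a smooth first integral $I(M,Q)$ with $\p_MI>0$.

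\subsection{Coordinates and potential}
Let $b=(M,\ba,Q)$ with $(M,Q)\in\CK$ and $\ba\in\R^3$ small. We write $a=|\ba|$, $\bar b=(M,0,Q)$ and $b_0=(M_0,0,Q_0)$. The notation $b\in\CK$ includes $\ba=0$. Let $r_{\pm,a}$ be the roots near $r_\pm$ of $\mu_a=(r^2+a^2)(1-r^2)-2Mr+Q^2$. We place all the black holes on $\R_t\times X$, where
\[
X=\{x\in\R^3:1-d\le|x|\le2+d\},\qquad r=r_{-,a}+(|x|-1)(r_{+,a}-r_{-,a}).
\]
The horizons are at $|x|=1$ and $|x|=2$. Put $\hat x=x/|x|$, $R=(\ba\times x)\cdot\p_x$ and
\[
\nu=3-2|x|,\quad \Xi=1+a^2,\quad \kappa=1+(\ba\cdot\hat x)^2,\quad \varrho^2=r^2+(\ba\cdot\hat x)^2,\quad V_a=\Xi\big((r^2+a^2)\p_t+R\big).
\]
The De Sitter-Kerr-Newman solution $U_b=(g_b,A_b)$ is given by
\begin{align*}
\varrho^2g_b^{-1}&=\mu_a\p_r^2+2\nu\p_rV_a-\frac{1-\nu^2}{\mu_a}V_a^2+\kappa g_{\mathbb S^2}^{-1}+\frac{(\Xi+\kappa)R^2+\Xi^2(2R\p_t+|\ba\times\hat x|^2\p_t^2)}{\kappa},\\
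A_b&=-\frac{Qr}{\Xi\varrho^2}(\dd t-R^\flat)+\frac{Q\ts_a}{\Xi}\dd t+Q\,\frac{\nu(r-\ts_a(r^2+a^2))-\varkappa_a}{\mu_a}\,\dd r.
\end{align*}
Here $R^\flat$ is dual to $R$ on the unit sphere, and
\[
\ts_a=\frac{r_{+,a}+r_{-,a}}{r_{+,a}^2+r_{-,a}^2+2a^2},\qquad \varkappa_a=r_{-,a}-\ts_a(r_{-,a}^2+a^2).
\]
The metric is obtained from the Boyer-Lindquist form by the substitution $\p_r\to\p_r+\nu V_a/\mu_a$. The potential is the Boyer-Lindquist one plus $Q(\Xi^{-1}\ts_a\dd t_{\rm BL}-\varkappa_a\dd r/\mu_a)$, and each of these three terms is divergence free. The constants make the last numerator vanish at both horizons. Thus $U_b$ is smooth in $(b,x)$, and
\begin{equation}\label{div}
{\rm div}_{g_b}A_b=0,\qquad A_b=\CO(|Q|).
\end{equation}
We fix $d>0$ so small that the slices $\{t\}\times X$ are spacelike, and so are the level sets of $|x|$ beyond the horizons. For $\ba=0$, with $c^2=(1-\nu^2)/\mu$, we have
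\begin{equation}\label{RN}
\begin{gathered}
g_b^{-1}=-c^2\p_t^2+2\nu\p_t\p_r+\mu\p_r^2+r^{-2}g_{\mathbb S^2}^{-1},\\
A_t=Q\Big(\ts-\frac1r\Big),\qquad A^r=-\frac{Q\varkappa}{r^2},\qquad |A|^2=\frac{(A^r)^2-A_t^2}{\mu}.
\end{gathered}
\end{equation}

\section{Main result}\label{S3}

\subsection{Function spaces and initial data}
Tensors are identified with their components in the coordinates $(t,x)$, and we write
\[
\|v\|_{s,t}=\|v\|_{H^s([t,t+1]\times X)}.
\]
Initial data on $\{0\}\times X$ consist of the induced metric, the second fundamental form, the pullback of $A$, the electric field, $\phi_0=\phi$ and $\phi_1=D_n\phi$, where $n$ is the future unit normal. They are assumed to be smooth and to satisfy the constraint equations. Let $\delta$ be their distance in $H^{N+2}(X)$ to the data of $(U_{b_0},0)$, and put
\[
\delta_\phi=\|(\phi_0,\phi_1)\|_{H^{N+2}},\qquad \ep=|q|+m+\delta.
\]
With $\langle\cdot\rangle$ the spherical mean, and $r_\pm$, $c$ those of $b_0$, let
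\[
\ell(\phi_0,\phi_1)=\frac1{r_+^2+r_-^2}\Big(r_-^2\langle\phi_0\rangle(r_-)+r_+^2\langle\phi_0\rangle(r_+)+\int_{r_-}^{r_+}c\,\langle\phi_1\rangle r^2\dd r\Big).
\]

\subsection{Main theorems}

\begin{theorem}\label{T1}
There exist $N$, $\ep_0>0$ and $C$, depending only on $(M_0,Q_0)$, with the following property. If $\ep\le\ep_0$, then \eqref{EMKG} has a smooth solution on $[0,\infty)\times X$ with the given data, for which the time slices and the lateral boundaries are spacelike. There are smooth curves $b(t)=(M(t),\ba(t),Q(t))$ and $z(t)\in\C$ such that for all $t\ge0$
\[
\big\|(U,\phi)-(U_{b(t)},z(t))\big\|_{C^2([t,t+1]\times X)}+|\ba(t)|+{\rm dist}\big((M(t),Q(t)),\mathcal D\big)\le C\ep.
\]
As $t\to\infty$, the curves have limits $b_\infty$ and $z_\infty$, and $(U,\phi)\to(U_{b_\infty},z_\infty)$ in $C^2$. Moreover $mz_\infty=0$ and $qQ_\infty z_\infty=0$.
\end{theorem}

To identify the limit, let $q\ne0$ and $m^2=\lambda q^2$. Along $\mathcal D$ we regard $G$, $H$ and $\varkappa$ as functions of $Q$, and define
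\[
\gamma_\lambda(Q)=Q^2G-\lambda H,\qquad \CN(Q)=2\int_Q^{Q_0}\frac{\gamma_\lambda(Q')}{\varkappa(Q')\,Q'}\,\dd Q'.
\]

\begin{theorem}\label{T2}
Fix $\lambda\ge0$. There are constants $C,c_1>0$ such that the following holds if $q\neq0$, $m^2=\lambda q^2$ and $\ep$ is small enough.
\begin{enumerate}
\item[(i)] If $\gamma_\lambda(Q_0)<0$, then $(U,\phi)$ stays $C\delta$-close to $(U_{b_0},0)$ in $C^2$, and $z_\infty=0$.
\item[(ii)] If $\gamma_\lambda(Q_0)>0$, then one of two alternatives occurs.

In the \emph{exceptional} case, the solution stays $C\delta$-close to $(U_{b_0},0)$ and $|\phi|\le C\delta_\phi e^{-c_1t}$. This is possible only if
\begin{equation}\label{cone}
|\ell(\phi_0,\phi_1)|\le C\ep\,\delta_\phi.
\end{equation}

Otherwise $Q_\infty\le Q_0-c_1$, and more precisely:
\begin{enumerate}
\item[(a)] if $\CN$ vanishes in $(0,Q_0)$ and its largest zero $Q_*$ there is simple, then $z_\infty=0$ and $|Q_\infty-Q_*|\le C\ep$;
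\item[(b)] if $\lambda=0$ and $\CN>0$ on $[0,Q_0)$, then $Q_\infty=0$ and $z_\infty\ne0$.
\end{enumerate}
In (a) and (b) we have $\big||z(t)|^2-\CN(Q(t))\big|\le C\ep$ for all $t$, and the solution converges to its limit at the rate $\CO(e^{-c_1q^2t})$, with a prefactor depending on the solution.
\end{enumerate}
\end{theorem}

Together with Lemma \ref{Lcurve}, this gives:

\begin{corollary}\label{C1}
Let $\Lambda M_0^2\le1/50$, $Q_0>0$, $m=0$, and let $q\ne0$ be small. Every sufficiently small perturbation which violates \eqref{cone} converges to a De Sitter-Kerr solution with $F=0$ and $\phi$ a nonzero constant.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The flux of $F$ through the spheres of constant $(t,|x|)$ is $4\pi Q(t)+\CO(\ep)$. The loss of charge is therefore not a gauge effect. It does not tend to zero with $\delta$ or $q$.
\item The violation of \eqref{cone} is an open condition, and it holds for data with $\delta$ arbitrarily small. Indeed, take the data of $(M_0,Q_0)$ with cosmological constant $3+m^2|z|^2$, where $z\neq0$ is small. The pullback of $A$ is then $\dd\chi$ for a radial function $\chi$. Put $\phi_0=ze^{iq\chi}$ and $\phi_1=0$. Then $D\phi=0$ on the initial slice, so the constraints hold, and $\ell=z(1+\CO(|q|))$.
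\item For $\lambda>0$ we have $\CN(Q)\to-\infty$ as $Q\to0$, so $Q_*$ exists in case (ii). It is simple for almost every $\lambda$: write $\CN=\CN_0-\lambda\CN_1$ and apply Sard's theorem to $\CN_0/\CN_1$. Then $\gamma_\lambda(Q_*)<0$, so the black hole overshoots the threshold of linear stability.
\item Some exceptional set is unavoidable, since $\phi=0$ is preserved. We confine it to the cone \eqref{cone} around a complex hyperplane. We do not prove that it is nowhere dense, and we do not treat large $q$.
\end{enumerate}
\end{remark}

\section{The reduced equations}\label{S4}

\subsection{Gauge}
The gauge is specified by a curve $b(t)$ and a source $\theta=(\theta^l,\theta_*)$, both to be chosen. Let $\bar g=g_{b(t)}$, with connection $\bar\nabla$, and put
\[
\mathcal C^l=g^{ij}\big(\Gamma^l_{ij}(g)-\Gamma^l_{ij}(\bar g)\big)-\theta^l,\qquad \mathcal C_*=g^{ij}\bar\nabla_iA_j-\theta^lA_l-\theta_*.
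\]
We solve the quasilinear wave system
\begin{equation}\label{red}
\CE(U)+\big(-\tfrac12\mathcal L_{\mathcal C}g,\ \dd\mathcal C_*\big)=S,\qquad D^iD_i\phi=m^2\phi.
\end{equation}
For $t\le1$ we take $b(t)=b_0$ and $\theta=0$. As usual, the initial lapse, shift and $A(n)$ are those of $U_{b_0}$, and their time derivatives are chosen so that $\mathcal C^l=\mathcal C_*=0$ at $t=0$. By the constraints, the conservation of the current and the Bianchi identity, $\mathcal C^l$ and $\mathcal C_*$ vanish everywhere, whatever the later choice of $b$ and $\theta$. Thus \eqref{EMKG} holds, and ${\rm div}_gA=\theta_*$.

Let $u=U-U_{b(t)}$ and $\mathfrak c=(\p_tb,\theta)$. After multiplying the Einstein component by $-2$, which we suppress from the notation, the first equation of \eqref{red} becomes
\begin{equation}\label{equ}
g^{ij}\p_i\p_ju+\mathcal G(x,b,\mathfrak c,\p\mathfrak c;u,\p u)=S.
\end{equation}
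Here $\mathcal G$ is smooth. By \eqref{div} it vanishes when $u$, $\mathfrak c$ and their derivatives do. For a curve $z(t)$, equal to $0$ for $t\le1$, the function $\psi=\phi-z(t)$ satisfies
\begin{equation}\label{eqpsi}
\begin{gathered}
(\Box_g-2iqA^i\p_i)(\psi+z)-(iq\theta_*+q^2|A|^2+m^2)\psi=S',\\
S'=(iq\theta_*+q^2|A|^2+m^2)z.
\end{gathered}
\end{equation}

A dot denotes linearization. At $b\in\CK$, the linearization of the left side of \eqref{equ} has the form $L_bu+J_b(\dot b(\cdot),\theta)$. It equals $\dot\CE_b(u+\dot U_b(\dot b(t)))$ plus a first order operator applied to
\begin{equation}\label{lingauge}
\dot{\mathcal C}=\Upsilon_bu+(\text{a term linear in }\p_t\dot b)-(\theta^l,\ \theta_*+\theta^lA_{b,l}).
\end{equation}
For $u=(h,\alpha)$, the operator $\Upsilon_b$ is
\[
\Upsilon_bu=\big({\rm div}\,h-\tfrac12\dd\,{\rm tr}\,h,\ {\rm div}\,\alpha-h^{ij}\nabla_iA_j\big).
\]
We write $P_b$ for any one of $L_b$, $\Box_{g_b}$ and $L_b\oplus\Box_{g_b}$, and $B_b^i\p_i$ for its first order part.

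\subsection{Null geodesics}
Let $b\in\CK$. We identify the future null covectors $\xi$ over a time slice, modulo dilations, with $S^*X$, and we parametrize the geodesic flow by $t$. A \emph{shell} is a set $\{r_1\le|x|\le r_2\}\subset X$ with $r_1<1$ and $r_2>2$. Orbits can leave a shell but cannot enter it.

Let $\mathsf L$ be the total angular momentum, and put
\[
\mathcal V=\frac{\mu}{r^2},\quad \mathsf h(r)={\rm sgn}(r-r_p)\sqrt{\mathcal V(r_p)-\mathcal V(r)},\quad x_s=\frac{\xi^r}{\mathsf L}-\mathsf h(r),\quad x_u=\frac{\xi^r}{\mathsf L}+\mathsf h(r).
\]
With the angular position and direction $\varsigma\in S^*\mathbb S^2$, these are coordinates near the trapped set $K=\{x_s=x_u=0\}$. In the affine parameter the radial equation is $r''=\mathsf L^2\mathsf h\mathsf h'$. Hence
\begin{equation}\label{flow}
\p_tx_s=-\omega x_s,\qquad \p_tx_u=\omega x_u,\qquad \p_t\varsigma=\tilde\omega\,Y_0(\varsigma).
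\end{equation}
Here $\omega$ and $\tilde\omega$ are positive functions of $(x_s,x_u)$. The field $Y_0$ is the geodesic field of $\mathbb S^2$, which is a Killing field on $S^*\mathbb S^2$. The Poisson bracket $\{\mathsf Lx_s,x_u\}=2\mu\mathsf h'$ does not vanish on $K$. We put
\[
\omega_0=\min_{b\in\CK}\omega|_K,\qquad \beta=\omega_0/4.
\]

The global picture is the following, see \cite[Section 6]{Va} and \cite{Hi1}. The orbits which tend to $K$ in the past form a smooth hypersurface $\Gamma_b$, equal to $\{x_s=0\}$ near $K$. Along them $|\xi|$ is bounded above and below. Every other orbit tends in the past to the conormal bundle of one of the two horizons. There $|\xi|$ grows exponentially as $t\to-\infty$, at a rate bounded below on $\CK$; this is the red-shift effect. The hypersurface $\Gamma_b$ separates these two families. We fix a defining function $\vartheta_b$ of $\Gamma_b$ which is smooth in $b$.

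In geometric optics, the amplitude $\mathsf a$ of a solution of $P_bv=0$ is transported by a matrix $\mathcal T$, times the scalar factor which conserves the current $|\mathsf a|^2\xi^i$. Over a time $T$ we always have $\|\mathcal T\|\le Ce^{CT}$.

\begin{lemma}\label{Ltrans}
Along $\Gamma_b$ we have $\|\mathcal T\|\le C_\eta e^{\eta T}$ for every $\eta>0$.
\end{lemma}
\begin{proof}
For $\Box_{g_b}$ we have $\mathcal T=1$. For $L_b$ it suffices, by continuity of the cocycle, to prove polynomial growth on $K$. Modulo terms of order zero, $L_b(h,\alpha)=0$ reads
\begin{gather*}
\Box h_{ij}=-4\big((\dd\alpha)_{il}F_j{}^l+(\dd\alpha)_{jl}F_i{}^l-\tfrac12g_{ij}F\cdot\dd\alpha\big),\\
\Box\alpha_j=({\rm div}\,h-\tfrac12\dd\,{\rm tr}\,h)^lF_{lj}+F^{il}\nabla_ih_{lj}+\nabla_j(h\cdot\nabla A).
\end{gather*}
Put $E_j=\xi^iF_{ij}$, $(F\alpha)_j=F_{jl}\alpha^l$ and $\upsilon=h(\xi,\cdot)-\frac12({\rm tr}\,h)\xi$. With a prime for $\nabla_\xi$, the transport equations are
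\begin{align*}
h'&=-2\big(\xi\otimes F\alpha+F\alpha\otimes\xi+\alpha\otimes E+E\otimes\alpha-(E\cdot\alpha)g\big),\\
\alpha'&=\tfrac12\big(F(\upsilon,\cdot)+h(E,\cdot)+(h\cdot\nabla A)\xi\big).
\end{align*}
We use a parallel null frame $(\xi,\underline\xi,e_1,e_2)$ along a circular null geodesic. Relative to a frame carried by the isometries, it evolves by a one-parameter group of Lorentz transformations fixing $\xi$. It therefore grows at most polynomially.

Since $E\cdot\xi=0$, we find
\[
\alpha(\xi)'=0,\qquad ({\rm tr}\,h)'=0,\qquad h(\xi,\cdot)'=-2\alpha(\xi)E.
\]
So these components, and $h_{11}+h_{22}$, are polynomially bounded. Let $\hat h$ be the trace free part of $(h_{AB})_{A,B=1,2}$. Modulo polynomially bounded terms,
\[
\hat h_{AB}'=-2(\alpha_AE_B+E_A\alpha_B-\delta_{AB}\alpha_CE_C),\qquad \alpha_A'=\tfrac12\hat h_{AB}E_B.
\]
This system conserves $|\hat h|^2+8\sum\alpha_A^2$, so $\hat h$ and $\alpha_A$ are polynomially bounded. Now $h'$ depends on $\alpha$ only through $\xi\wedge\alpha$, which we have bounded. Hence all of $h$ is polynomially bounded, and then so is $\alpha$.
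\end{proof}

\section{High frequencies}\label{S5}

Let $P=g^{ij}\p_i\p_j+B^i\p_i$ be a system with smooth real coefficients on $[0,\tau+1]\times X$. We call it \emph{$\delta_1$-adapted} if there is a curve $b(t)\in\CK$ with
\[
\|g-g_{b(t)}\|_{C^{k_0}}+\|B-B_{b(t)}\|_{C^{k_0}}+\|\p_tb\|_{C^{k_0}}\le\delta_1.
\]
Here $k_0$ is a large absolute constant. We use the pseudodifferential calculus only for operators and Sobolev spaces of a fixed range of orders. Its bounds then involve finitely many derivatives of the symbols, and $k_0$ is chosen to cover them. In particular $k_0$ does not depend on the index $s$ below.

For a spacetime multi-index $\alpha$, the terms of $\p^\alpha(Pv)$ with more than $|\alpha|$ derivatives on $v$ are
\[
P^{(\alpha)}v=P\p^\alpha v+\sum_l\alpha_l(\p_lg^{ij})\p_i\p_j\p^{\alpha-e_l}v.
\]

\begin{proposition}\label{PA}
There is $s_0$ such that for all even $s\ge s_0$ and all $C_0$ there are $\delta_1>0$ and $C$, independent of $\tau$, with the following property. Suppose that $P$ is $\delta_1$-adapted, $v$ is smooth, and
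\begin{equation}\label{hyp}
\|P^{(\alpha)}v\|_{0,t}\le C_0\|v\|_{|\alpha|,t}+\mathsf F(t)\qquad\text{for }|\alpha|\in\{s-1,s\},\ 0\le t\le\tau.
\end{equation}
Then
\begin{equation}\label{HF}
\|v\|_{s,\tau}\le C\Big(e^{-\beta\tau}\|v\|_{s+1,0}+\sup_{0\le t\le\tau}e^{-\beta(\tau-t)}\big(\|v\|_{0,t}+\mathsf F(t)\big)\Big).
\end{equation}
\end{proposition}

The constant $C_0$ need not be small. This is what allows us to use the estimate at top order in the quasilinear problem.

We fix shells $X'\Subset X''\Subset X$. We first need an invariant hypersurface for the flow of $g$. Its construction is a form of the graph transform of \cite{HPS}.

\begin{lemma}\label{Lhyp}
Let $\delta_1$ be small. Over a neighborhood of $X''$ there is a smooth function $\vartheta$ on $[0,\tau+1]\times S^*X$ whose zero set is invariant under the null geodesic flow of $g$, and such that $\vartheta-\vartheta_{b(t)}=\CO(\delta_1)$ in $C^{k_0-4}$, uniformly in $\tau$.
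\end{lemma}
\begin{proof}
Let $\Gamma(t)$ be the image of $\Gamma_{b(0)}$ under the flow of $g$. In the coordinates \eqref{flow} attached to $b(t)$, the generator $(Y^s,Y^u,Y^\varsigma)$ of this flow differs from \eqref{flow} by $\CO(\delta_1)$. We write the part of $\Gamma(t)$ in a small region $|x_u|\le d_1$ as a graph $x_s=\Phi(t,x_u,\varsigma)$. With $Y^c=(Y^u,Y^\varsigma)$,
\[
\p_t\Phi+Y^c(t,\Phi,\cdot)\cdot\nabla\Phi=Y^s(t,\Phi,\cdot),\qquad \Phi|_{t=0}=0.
\]
The characteristics leave the region through $|x_u|=d_1$, so no boundary condition is needed.

Give the $(x_u,\varsigma)$ space the product metric, with a large weight on $\dd x_u^2$. Recall that $Y_0$ is Killing and $\omega>0$. For any given $\eta>0$ we can therefore choose the weight, $d_1$ and $\delta_1$ so that the symmetric part of $\nabla Y^c$ is at least $-\eta$. Now differentiate the equation $j\le k=k_0-3$ times. As long as $\|\Phi\|_{C^k}$ is small, we obtain along characteristics
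\[
\frac{\dd}{\dd t}|\nabla^j\Phi|\le-\frac{\omega_0}2|\nabla^j\Phi|+C\sum_{i<j}|\nabla^i\Phi|+C\|\Phi\|_{C^k}^2+C\delta_1.
\]
Induction on $j$ and a continuity argument give $\|\Phi\|_{C^k}\le C\delta_1$ for all times. The equation then bounds the time derivatives.

By comparison with the flow of $g_{b(t)}$, there is a fixed $T_1$ such that all orbits in $\Gamma(\cdot)$ outside this graph leave $X$ within time $T_1$. So for $t\ge T_1$, the set $\Gamma(t)$ is the image of the graph at time $t-T_1$. For $t\le T_1$ it is the image of $\Gamma_{b(0)}$. In both cases, smooth dependence of flows on bounded time intervals shows that $\Gamma(t)$ is $\CO(\delta_1)$-close to $\Gamma_{b(t)}$ near $X''$. It is therefore the zero set of a function $\vartheta$ as stated.
\end{proof}

We extend $\vartheta$ from the future light cone to a real even symbol on spacetime, homogeneous of degree one. With $\mathsf p=g^{ij}\xi_i\xi_j$, invariance gives
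\begin{equation}\label{bracket}
\{\mathsf p,\vartheta\}=\mathsf c\,\vartheta+\mathsf c'\,\mathsf p,
\end{equation}
where $\mathsf c$ and $\mathsf c'$ are uniformly bounded symbols of orders $1$ and $0$. Put $\Theta={\rm Op}(\vartheta)$. All pseudodifferential operators below have kernels supported close to the diagonal.

\begin{proof}[Proof of Proposition \ref{PA}]
\emph{Step 1: two equations.} Let $\Delta$ be the Euclidean Laplacian of $\R^4$ and $\Delta^{-1}$ a parametrix. Put $y=\Delta^{s/2}v$ and $w=\Theta y$. Summing the $P^{(\alpha)}v$ with the coefficients of $\Delta^{s/2}$ gives
\begin{equation}\label{eqy}
\tilde Py=f,\qquad \tilde P=P+s\sum_l(\p_lg^{ij})\p_l\p_i\p_j\Delta^{-1}.
\end{equation}
Locally in the interior, $f$ is bounded in $L^2$ by $\|v\|_{H^s}+\mathsf F$. Since $\Theta$ is scalar, \eqref{bracket} gives
\begin{equation}\label{eqw}
(\tilde P+\mathsf C)w=Q_1f+Q_1'y.
\end{equation}
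Here $\mathsf C$ is scalar, with principal symbol a constant multiple of $\mathsf c$, and $Q_1,Q_1'$ have order one. The right side is thus bounded in $H^{-1}$ by $\|v\|_{H^s}+\mathsf F$.

\emph{Step 2: finite time estimates.} Define
\begin{gather*}
\mathsf m(t)=\|v\|_{H^s([t,t+1]\times X')}+\|w\|_{L^2([t,t+1]\times X')},\qquad \mathsf M=\sup_{1\le t\le\tau-2}e^{-\beta(\tau-t)}\mathsf m(t),\\
\mathsf R=e^{-\beta\tau}\|v\|_{s+1,0}+\sup_{t\le\tau}e^{-\beta(\tau-t)}\big(\|v\|_{s-1,t}+\mathsf F(t)\big).
\end{gather*}
The energy estimate for the systems \eqref{hyp} gives
\begin{equation}\label{fin1}
\|v\|_{s+1,t}\le Ce^{Ct}e^{\beta\tau}\mathsf R.
\end{equation}
There is a fixed $T_0\geq3$ such that every past directed causal curve lies in the interior of $X'$ after a time $T_0-1$. The energy estimate with $|\alpha|=s-1$ therefore gives
\begin{equation}\label{fin2}
\|v\|_{s,t}\le C\|v\|_{H^s([t-T_0,t-T_0+1]\times X')}+C\sup_{t-T_0\le t'\le t}\big(\|v\|_{s-1,t'}+\mathsf F(t')\big).
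\end{equation}
Together these imply
\begin{equation}\label{fin3}
\|v\|_{s,t}\le Ce^{\beta(\tau-t)}(\mathsf M+\mathsf R),\qquad 0\le t\le\tau.
\end{equation}
Elliptic regularity and real principal type propagation for \eqref{eqw} carry the bound on $w$ from $X'$ to $X''$ in the same way:
\begin{equation}\label{fin4}
\|w\|_{L^2([t,t+2]\times X'')}\le Ce^{\beta(\tau-t)}(\mathsf M+\mathsf R),\qquad T_0+2\le t\le\tau-2.
\end{equation}
It suffices to prove $\mathsf M\le C\mathsf R$. Indeed, \eqref{HF} then follows from \eqref{fin3} and the inequality $\|v\|_{s-1,t}\le\eta\|v\|_{s,t}+C_\eta\|v\|_{0,t}$.

\emph{Step 3: defect measures.} Suppose that no $\delta_1$ and $C$ work. Then there is a sequence of examples, indexed by $n$, with $\delta_1\to0$ and $\mathsf R/\mathsf M\to0$. Let $\mathsf M$ be attained at $t_n$. By \eqref{fin1}, $t_n\to\infty$. We translate $t_n$ to $0$ and normalize $\mathsf m(0)=1$.

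Along a subsequence, the coefficients and the symbols $\vartheta$ converge locally to those of a single stationary black hole $b\in\CK$. Locally, $\mathsf F_n\to0$ and $v_n\to0$ in $H^{s-1}$. By \eqref{fin3} and \eqref{fin4}, the sequences $y_n$ and $w_n$ are locally bounded in $L^2$ on $(-\infty,2)\times{\rm int}\,X''$, and they tend weakly to zero. Let $\mathfrak m_y$ and $\mathfrak m_w$ be the traces of their microlocal defect measures. Their mass over $[-T,1-T]$ is at most $Ce^{2\beta T}$.

We use the standard transport theorem for such measures, see \cite{Ge,BuLe}. If a weakly null sequence in $L^2_{\rm loc}$ solves a system with scalar principal symbol $\mathsf p$, up to an error tending to zero in $H^{-1}_{\rm loc}$, then its matrix valued measure lives on $\mathsf p=0$ and is transported by geometric optics. The proof pairs the equation with test operators of order $-1$. It applies to our $n$-dependent operators, because their commutators with a fixed test operator converge in norm on $L^2$.

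The sequence $f_n$ is bounded in $L^2_{\rm loc}$ and tends weakly to zero, so it tends to zero in $H^{-1}_{\rm loc}$. Let $\varphi_T$ be the flow. For Borel sets $E$ we obtain
\begin{equation}\label{transport}
\mathfrak m_y(E)\le C\int_{\varphi_{-T}E}j_T\,\dd\mathfrak m_y,\qquad j_T=\Big(\frac{|\xi_{\rm final}|}{|\xi_{\rm initial}|}\Big)^{2s-1}\|\mathcal T\|^2.
\end{equation}
The exponent $2s-1$ arises because $y$ has amplitude $|\xi|^s\mathsf a$, while the conserved density is $|\mathsf a|^2\xi^t$. The past light cone is treated in the same way as the future one.

Take $s_0$ large. By the red-shift effect, every point outside $\Gamma_b$ then satisfies $j_T\le e^{-(2\beta+1)T}$ on its past orbit for all large $T$. We apply \eqref{transport} to the points of a slab for which this holds for all $T\ge T_2$. Letting first $T$ and then $T_2$ tend to infinity, we see that $\mathfrak m_y$ is supported over $\Gamma_b$.

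\emph{Step 4: $\mathfrak m_y=0$.} Let $\mathsf A$ have a real symbol $\mathsf b$ of order zero, supported near $K$ and near $[-T,1-T]$. We have
\[
\langle[\Theta,\mathsf A]y_n,y_n\rangle=\langle\mathsf Ay_n,\Theta^*y_n\rangle-\langle w_n,\mathsf A^*y_n\rangle,
\]
and $\Theta^*-\Theta$ has order zero. Hence
\[
\Big|\int\{\vartheta_b,\mathsf b\}\,\dd\mathfrak m_y\Big|\le Ce^{2\beta T}\sup|\mathsf b|.
\]
Choose $\mathsf b=\chi\arctan(x_u/\eta)$, with $\chi\ge0$ a cutoff independent of $\eta$. On the support of $\mathfrak m_y$ near $K$ we have $\{\vartheta_b,x_u\}\ne0$. It follows that the part of $\mathfrak m_y$ near $K$, over $[-T,1-T]$, in $\{|x_u|\le\eta\}$, has mass at most $C\eta e^{2\beta T}$.

For large $T$, the map $\varphi_{-T}$ sends the part of $\Gamma_b$ over $[0,1]$ into this region, with $\eta=Ce^{-7\omega_0T/8}$. By Lemma \ref{Ltrans}, $j_T\le Ce^{\omega_0T/8}$ there. Since $2\beta=\omega_0/2$, \eqref{transport} bounds the mass over $[0,1]$ by $Ce^{-\omega_0T/4}$. So this mass is zero, and the same holds over every slab.

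\emph{Step 5: $\mathfrak m_w=0$.} We now know that $v_n\to0$ in $H^s_{\rm loc}$ in the interior of $X''$. By \eqref{fin2} this holds on all of $X$. So $f_n\to0$ in $L^2_{\rm loc}$, and the right side of \eqref{eqw} tends to zero in $H^{-1}_{\rm loc}$.

Thus \eqref{transport} holds for $\mathfrak m_w$, with $j_T$ multiplied by $(\vartheta_{\rm final}/\vartheta_{\rm initial})^2$. On $\Gamma_b$ this ratio is defined by continuity, using \eqref{bracket}. Outside $\Gamma_b$ the new factor stays bounded as $T\to\infty$, so Step 3 applies again. On $\Gamma_b$ it is $\CO(e^{-\omega_0T})$, by \eqref{flow}. This beats both $\|\mathcal T\|^2$ and the mass bound $e^{\omega_0T/2}$. Hence $\mathfrak m_w=0$, which contradicts $\mathsf m(0)=1$.
\end{proof}

\section{Perturbation theory}\label{S6}

We fix a large even $s\ge\max(s_0+2,12)$ and an even $N\ge\max(s+4,k_0+4)$.

\subsection{The linear problem}
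We use three known results for $b\in\CK$.
\begin{enumerate}
\item[(F1)] For $s$ large, the inverse of $e^{i\sigma t}P_be^{-i\sigma t}$ on $X$ exists for ${\rm Im}\,\sigma\gg1$. It continues meromorphically to ${\rm Im}\,\sigma>-\beta$ as an operator $H^{s-2}(X)\to H^{s-1}(X)$. It preserves smoothness, and its poles have finite rank and smooth resonant states. See \cite{Va} and, for systems, \cite[Section 5]{HiVa1}.
\item[(F2)] Smooth solutions of $\Box_{g_b}\psi=0$ converge exponentially to constants. See \cite{BoHa,HiVa2}.
\item[(F3)] (Hintz's generalized mode stability theorem \cite[Section 5]{Hi1}.) Let $u=\sum_{j=0}^kt^je^{-i\sigma t}u_j(x)$ be smooth, with ${\rm Im}\,\sigma\ge0$ and $\dot\CE_bu=0$. Then
\[
u=\dot U_b(\dot b)+(\mathcal L_Vg_b,\ \mathcal L_VA_b+\dd\chi)
\]
for some $\dot b\in\C^5$, a smooth vector field $V$ and a smooth function $\chi$.
\end{enumerate}
Statement (F3) does not depend on the coordinates chosen for the family $U_b$. Nor does it depend on the width $d$. Indeed, beyond the horizons $|x|$ is a time function, and solutions are determined up to gauge by their Cauchy data.

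Fix a smooth function $\zeta(t)$, equal to $0$ for $t\le5/4$ and to $1$ for $t\ge7/4$. Let
\[
\mathcal Z_b=\{u\in H^{s-1}([0,1]\times X):L_bu=0,\ \Upsilon_bu=0\}.
\]

\begin{lemma}\label{Llin}
For each $b\in\CK$ there are $\beta_b,C_b>0$ and a bounded finite rank map $\Pi_b:u\mapsto(\dot b,\theta)$, from $\mathcal Z_b$ to $\R^5\times C_c^\infty((1,2)\times X)$, with the following property. The solution $u^c$ of
\[
L_bu^c+J_b(\zeta\dot b,\theta)=0,\qquad u^c=u\ \text{ for }t\le1,
\]
satisfies $\|u^c\|_{0,t}\le C_be^{-\beta_bt}\|u\|_{s-1,0}$. Likewise, if $\Box_{g_b}\psi=0$, there is a constant $\dot z$, depending linearly and boundedly on $\psi$, such that $\|\psi-\zeta\dot z\|_{0,t}\le C_be^{-\beta_bt}\|\psi\|_{s-1,0}$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{PA} with index $s-2$ to $v=e^{-i\sigma t}v_0(x)$, where $-\beta/2\le{\rm Im}\,\sigma\le C$, and let $\tau\to\infty$. This gives
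\[
\|v\|_{s-2,0}\le C(\|P_bv\|_{s-2,0}+\|v\|_{0,0}).
\]
For large $|{\rm Re}\,\sigma|$ the last term can be absorbed. So the resolvent in (F1) has finitely many poles in ${\rm Im}\,\sigma\ge-\beta/2$, and it obeys this bound at infinity in the strip. Choose $\beta_b<\beta/2$ so that no pole has $-\beta_b\le{\rm Im}\,\sigma<0$.

Extend $u\in\mathcal Z_b$ to $t\ge0$ as a solution of $L_bu=0$. Then $\Upsilon_bu=0$ persists. Cut $u$ off near $t=0$, take the Fourier transform in $t$, and shift the contour to ${\rm Im}\,\sigma=-\beta_b$. By Plancherel's theorem and the density of smooth sources,
\[
u=u_{\rm res}+\tilde u,\qquad \|\tilde u\|_{0,t}\le Ce^{-\beta_bt}\|u\|_{s-1,0}.
\]
Here $u_{\rm res}$ depends boundedly on $u$. It lies in a finite dimensional space of sums of smooth generalized modes of $L_b$ with ${\rm Im}\,\sigma\ge0$.

The sum of nondecaying modes $\Upsilon_bu_{\rm res}=-\Upsilon_b\tilde u$ decays, so it vanishes. Hence $\dot\CE_bu_{\rm res}=0$, and (F3) applies to each frequency. We choose real $\dot b$, $V$ and $\chi$ depending linearly on $u_{\rm res}$, and put
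\[
u^c=u-\zeta\dot U_b(\dot b)-\big(\mathcal L_{\zeta V}g_b,\ \mathcal L_{\zeta V}A_b+\dd(\zeta\chi)\big).
\]
Then $\dot\CE_b(u^c+\dot U_b(\zeta\dot b))=0$. Define $\theta$ by requiring that \eqref{lingauge} vanish for $(u^c,\zeta\dot b,\theta)$. As $\Upsilon_bu=0$, this $\theta$ is smooth and depends only on $u_{\rm res}$. For $t\le5/4$ we have $u^c=u$, and for $t\ge7/4$ we have $u^c=\tilde u$. So $\theta$ vanishes at these times, and $u^c$ has the required properties.

For $\psi$, the same expansion holds, and $\psi_{\rm res}$ is constant by (F2).
\end{proof}

\subsection{One nonlinear step}
We construct times $0=t_0<t_1<\cdots$, with $T_k=t_{k+1}-t_k\ge3$. On $[t_k,t_{k+1}+1]$ we take
\[
b(t)=b_k+\zeta(t-t_k)(b_{k+1}-b_k),\qquad z(t)=z_k+\zeta(t-t_k)(z_{k+1}-z_k),
\]
with $z_0=0$, and $\theta$ supported in $(t_k+1,t_k+2)$. Let $|\cdot|_t$ be the $C^{N+2}$ norm on $[t,t+1]\times X$. Our induction hypothesis is:
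\begin{enumerate}
\item[$(B_k)$] The solution exists for $t\le t_k+1$, with $\bar b(t)\in\CK$, $|z(t)|\le R_0$ and $|\ba(t)|\le\delta_0$. For $t\le t_k$,
\[
\|u\|_{N,t}+\|\psi\|_{N,t}+|\mathfrak c|_t+|\p_tz|_t\le\delta_0.
\]
\end{enumerate}
The constant $R_0$ will depend only on $\CK$. Then $\delta_0$ is chosen small, and finally $\ep_0\ll\delta_0$. Implicit constants may depend on $\CK$ and $R_0$, but not on $k$, $\delta_0$ or $\ep$. Put
\begin{align*}
W_k&=e^{-\beta t_k}\|u\|_{s+1,0}+\sup_{t\le t_k}e^{-\beta(t_k-t)}\big(\|u\|_{0,t}+|\mathfrak c|_t+\|S\|_{s,t}\big),\\
Z_k&=e^{-\beta t_k}\|\psi\|_{s+3,0}+\sup_{t\le t_k}e^{-\beta(t_k-t)}\big(\|\psi\|_{0,t}+|\p_tz|_t+\|S'\|_{s+2,t}\big).
\end{align*}
Local theory gives $(B_0)$, as well as $W_0\lesssim\delta$ and $Z_0\lesssim\delta_\phi$.

\begin{lemma}\label{Ltop}
Under $(B_k)$ we have $\|u\|_{s,t_k}\lesssim W_k$ and $\|\psi\|_{s+2,t_k}\lesssim Z_k$. Moreover
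\begin{equation}\label{top}
\|(u,\psi)\|_{N,t_k}\lesssim\ep+W_k+Z_k.
\end{equation}
\end{lemma}
\begin{proof}
We apply Proposition \ref{PA} to \eqref{equ} with index $s$, to \eqref{eqpsi} with index $s+2$, and to the whole system \eqref{red} for $(u,\psi)$ with index $N$. In each case $B$ is the derivative of the equation with respect to the first derivatives of the unknown $v$, evaluated on the solution. Since $N\ge k_0+4$, the operator is $\CO(\delta_0)$-adapted to the curve $\bar b(t)$. In the third case this uses that $\p\phi$ and $q$ are small, so that the first order coupling between $u$ and $\psi$ is small.

Differentiate the equation $|\alpha|$ times. In the terms other than $P^{(\alpha)}v$, no factor carries more than $|\alpha|$ derivatives of $v$. Sobolev's product inequalities and $(B_k)$ bound these terms by $C\|v\|_{|\alpha|,t}+C\mathsf F(t)$. In the three cases, $\mathsf F$ is respectively
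\[
|\mathfrak c|_t+\|S\|_{s,t},\qquad |\p_tz|_t+\|S'\|_{s+2,t},\qquad |\mathfrak c|_t+|\p_tz|_t+\ep.
\]
For the last one, note that $(U_b,z)$ is an exact solution when $q=m=0$ and $b$, $z$ are constant.
\end{proof}

Let $\mathsf S_k$ and $\mathsf S_k'$ be the suprema of $\|S\|_{s,t}$ and $\|S'\|_{s+2,t}$ over $t_k\le t\le t_{k+1}$.

\begin{lemma}\label{Lstep}
Assume $(B_k)$. Using only the solution for $t\le t_k+1$, we can choose $T_k\lesssim1$, $b_{k+1}$, $\theta$ and $z_{k+1}$ so that the following holds. On the new step $|\mathfrak c|_t\lesssim W_k$ and $|z_{k+1}-z_k|\lesssim Z_k$. If $(B_{k+1})$ holds, then for $t_k\le t\le t_{k+1}$
\begin{gather}
\|u\|_{s,t}\lesssim\hat W_k:=W_k+\mathsf S_k,\qquad \|\psi\|_{s+2,t}\lesssim\hat Z_k:=Z_k+\mathsf S_k',\label{st1}\\
W_{k+1}\le\tfrac14W_k+C\mathsf S_k,\qquad Z_{k+1}\le\tfrac14Z_k+C\mathsf S_k'.\label{st2}
\end{gather}
\end{lemma}
\begin{proof}
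Translate $t_k$ to $0$. Fix $b_*\in\CK$, suppose $|\bar b_k-b_*|\le d_*$, and put $\delta_*=\delta_0+d_*$. On $[0,1]$ we have $\mathfrak c=0$ and the gauge condition holds. By Lemma \ref{Ltop},
\[
\|u\|_{s,0}\lesssim W_k,\qquad \|L_{b_*}u\|_{0,0}+\|\Upsilon_{b_*}u\|_{0,0}\lesssim\delta_*W_k+\mathsf S_k.
\]
Let $u_*$ be the orthogonal projection of $u$ onto $\mathcal Z_{b_*}$ in $H^{s-1}$. The embedding $H^s\subset H^{s-1}$ is compact, so Ehrling's lemma gives, for every $\eta>0$,
\[
\|u-u_*\|_{s-1,0}\le\eta W_k+C_\eta(\delta_*W_k+\mathsf S_k).
\]
Choose $(b_{k+1}-b_k,\theta)=\Pi_{b_*}u_*$, and let $u^c$ be given by Lemma \ref{Llin}.

On a step of length $T$, the energy estimate gives \eqref{st1} with a constant $C_T$. By \eqref{equ},
\[
\|L_{b_*}(u-u^c)\|_{0,t}\le C_T\delta_*\hat W_k+\mathsf S_k.
\]
A second energy estimate bounds $u-u^c$. We insert this bound and the decay of $u^c$ in the definition of $W_{k+1}$. Since $\mathfrak c$ is supported in $[1,2]$, we obtain
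\[
W_{k+1}\le\big(C_{b_*}e^{-\beta_{b_*}T}+C_T(\eta+C_\eta\delta_*)\big)W_k+C_{T,\eta}\mathsf S_k.
\]
The same argument applies to $\psi$, with $z_{k+1}-z_k=\dot z$.

We choose first $T$, then $\eta$, then $\delta_*$, all depending only on $b_*$, so that both contraction factors are at most $1/4$. Finitely many of the resulting balls $|b-b_*|<d_*$ cover $\CK$. This makes all constants uniform.
\end{proof}

From now on, put
\[
\rho_k=|z_k|,\qquad e_k=q^2|Q_k|+m^2,\qquad f_k=\rho_k^2e_k.
\]

\begin{lemma}\label{Lrec}
Under $(B_{k+1})$,
\begin{align}
Z_{k+1}&\le\tfrac12Z_k+C\rho_k(e_k+|q|W_k),& \hat Z_k&\lesssim Z_k+\rho_k(e_k+|q|W_k),\label{recZ}\\
W_{k+1}&\le\tfrac12W_k+C(f_k+Z_k^2+|q|\rho_kZ_k),& \hat W_k&\lesssim W_k+f_k+Z_k^2+|q|\rho_kZ_k.\label{recW}
\end{align}
\end{lemma}
\begin{proof}
We omit the index $k$. On the step, \eqref{div} and \eqref{st1} give
\[
\|A\|_{s,t}\lesssim|Q|+\hat W,\qquad \|D\phi\|_{s,t}\lesssim\hat Z+|q|\rho(|Q|+\hat W).
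\]
By Moser's inequality and $(B_{k+1})$, we have $\||A|^2\|_{s+2,t}\lesssim\|A\|_{L^\infty}\lesssim|Q|+\hat W$. Therefore
\[
\mathsf S'\lesssim(\rho+Z)(e+|q|\hat W),\qquad \mathsf S\lesssim\hat Z^2+|q|\rho\hat Z+f+\ep^2\hat W.
\]
Substitute the first inequality into the second and absorb the small multiples of $\mathsf S$. This yields
\[
\mathsf S\lesssim f+Z^2+|q|\rho Z+\ep^2W,\qquad \mathsf S'\lesssim\rho(e+|q|W)+\ep Z.
\]
Now use \eqref{st2}.
\end{proof}

Adding \eqref{recZ} and \eqref{recW} gives $W_{k+1}+Z_{k+1}\le\frac34(W_k+Z_k)+C\ep^2$. As long as the induction hypothesis holds, we thus have
\begin{equation}\label{small}
W_k+Z_k\lesssim\ep.
\end{equation}
Put $\mathsf P_k=\rho_kZ_k+C_1Z_k^2$, with $C_1$ large. Since $\rho_{k+1}\le\rho_k+CZ_k$, \eqref{recZ} implies
\begin{equation}\label{recP}
\mathsf P_{k+1}\le\tfrac34\mathsf P_k+C(f_k+|q|\rho_k^2W_k).
\end{equation}
Summing \eqref{recW}, \eqref{recP} and the square of \eqref{recZ}, we obtain under $(B_k)$
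\begin{equation}\label{sums}
\sum_{j\le k}(W_j+\mathsf P_j)\lesssim\delta+\sum_{j<k}f_j,\qquad \sum_{j\le k}Z_j^2\lesssim\ep\Big(\delta+\sum_{j<k}f_j\Big).
\end{equation}

\section{Proof of the main theorems}\label{S7}

\subsection{Computation of the drift}
Let $S_{b,z}$ be the source $S$ evaluated on $(U_b,z)$ with $z$ constant.

\begin{lemma}\label{Lflux}
For $b\in\CK$ there are linear functionals $\ell_b(v)(t)\in\R^5$ and $\ell^0_b(\phi)(t)\in\C$, smooth in $b$ and bounded by the derivatives of order at most one at time $t$, such that
\[
\ell_b(\dot U_b(\dot b))=\dot b,\qquad \ell^0_b(1)=1,\qquad \p_t\ell_b(v)=\mathcal F_b(\dot\CE_bv),\qquad \p_t\ell_b^0(\phi)=\mathcal F^0_b(\Box_{g_b}\phi).
\]
The functionals $\mathcal F_b$ and $\mathcal F_b^0$ are bounded on $C^0(\{t\}\times X)$, and
\[
\mathcal F_b(S_{b,z})=-q^2|z|^2\varkappa Q\,(\ts Q,0,1),\qquad \mathcal F_b^0(q^2|A_b|^2+m^2)=\gamma.
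\]
\end{lemma}
\begin{proof}
Let $\Sigma$ be the sphere $|x|=3/2$ at time $t$, with area radius $\mathfrak r$ and mean curvature vector $\mathbf H$. Consider the charge, the renormalized Hawking mass, and the Komar integrals of the rotation fields $\Omega$:
\begin{gather*}
\mathfrak Q=\frac1{4\pi}\int_\Sigma\star F,\qquad \mathfrak M=\frac{\mathfrak r}2\Big(1-\frac1{16\pi}\int_\Sigma g(\mathbf H,\mathbf H)+\frac{\mathfrak Q^2}{\mathfrak r^2}-\mathfrak r^2\Big),\\
\mathfrak J_\Omega=\int_\Sigma\star\big(\dd\Omega^\flat+4A(\Omega)F\big).
\end{gather*}
On the family $U_b$ they equal $Q$, $M$ and a nonzero multiple of $M\ba$, up to $\CO(a^2)$. Let $\ell_b$ be their linearization at $U_b$, with the $\mathfrak J$ components normalized so that $\ell_b(\dot U_b(\dot b))=\dot b$.

For the charge, the balance law is Stokes' theorem. Its flux is $\langle r^2\nabla_iF^{ir}\rangle$. On $S_{b,z}$ this equals $q^2|z|^2r^2A^r=-q^2|z|^2\varkappa Q$, by \eqref{RN}.

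The linearized mass is invariant under rotations, so we may replace $v$ by its average over $SO(3)$. For spherically symmetric fields we have the classical identity
\[
\p_t\mathfrak M=\frac{\mathfrak Q}{\mathfrak r}\p_t\mathfrak Q+\mathfrak r^2\big(\mathsf T_{tj}-g_{tj}{\rm tr}_2\mathsf T\big)\nabla^j\mathfrak r,\qquad 2\mathsf T={\rm Ein}(g)+3g-2T^F,
\]
where ${\rm tr}_2$ is the trace on the orbit space. Its linearization is the required law. On $S_{b,z}$ we have $\mathsf T_t{}^r=q^2|z|^2A_tA^r$. The flux is therefore $q^2|z|^2r^2A^r(Q/r+A_t)=-q^2|z|^2\varkappa\ts Q^2$.

For $\mathfrak J_\Omega$ we may average $v$ along the flow of $\Omega$. For $\Omega$-invariant fields,
\[
\nabla^i\big(\nabla_i\Omega_j+2A(\Omega)F_{ij}\big)=-({\rm Ric}-3g-2T^F)_{jl}\Omega^l+2A(\Omega)\nabla^iF_{ij}+(\tfrac12F^2-3)\Omega_j.
\]
The last term has no flux through $\R\times\Sigma$. Linearizing gives the law, and its flux vanishes on spherically symmetric sources.

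Finally, put
\[
\ell_b^0(\phi)=\frac1{r_+^2+r_-^2}\Big(r_-^2\langle\phi\rangle(r_-)+r_+^2\langle\phi\rangle(r_+)-\int_{r_-}^{r_+}\langle\nabla^t\phi\rangle r^2\dd r\Big).
\]
We have $\nabla^r\phi=\mp\p_t\phi$ at $r=r_\pm$. So the law holds with
\[
\mathcal F_b^0(f)=-\frac1{r_+^2+r_-^2}\int_{r_-}^{r_+}\langle f\rangle r^2\dd r.
\]
The value $\gamma$ follows from \eqref{RN}.
\end{proof}

We define corrected parameters and an error term by
\begin{gather*}
\tilde b_k=b_k+\ell_{\bar b_k}(u)(t_k)=b_k+\CO(W_k),\qquad \tilde z_k=\ell^0_{\bar b_k}(\phi)(t_k)=z_k+\CO(Z_k),\\
\ep_k=|\ba_k|+\ep,\qquad \mathsf r_k=\ep_k(f_k+W_k+\mathsf P_k)+Z_k^2.
\end{gather*}
The next lemma is the discrete form of \eqref{ODE}. Its coefficients are evaluated at $\bar b_k$.

\begin{lemma}\label{Lmod}
Under $(B_{k+1})$,
\begin{align}
\tilde b_{k+1}-\tilde b_k&=-T_kq^2\rho_k^2\varkappa Q_k\,(\ts Q_k,0,1)+\CO(\mathsf r_k),\label{mb}\\
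\tilde z_{k+1}-\tilde z_k&=T_k\gamma z_k+\CO\big(\ep_k(Z_k+\rho_ke_k)+|q|\rho_kW_k\big),\label{mz}\\
|\tilde z_{k+1}|^2-|\tilde z_k|^2&=2T_k\gamma\rho_k^2+\CO\big(\ep_k(f_k+\mathsf P_k)+|q|\rho_k^2W_k\big).\label{mn}
\end{align}
The error in \eqref{mn} is $\CO(\mathsf r_k)$.
\end{lemma}
\begin{proof}
On the step, $v=U-U_{b_k}$ is $\CO(\hat W_k)$ in $C^2$. Since $\CE(U_{b_k})=0$,
\[
\dot\CE_{\bar b_k}v=S+\CO(\ep_k\hat W_k).
\]
We have $\phi=z_k+\CO(\hat Z_k)$ and
\[
D\phi=-iqz_kA_{\bar b_k}+\CO\big(\hat Z_k+|q|\rho_k(\hat W_k+|\ba_k||Q_k|)\big).
\]
By Lemma \ref{Lrec}, this gives $S=S_{\bar b_k,z_k}+\CO(\mathsf r_k)$, and also $\ep_k\hat W_k\lesssim\mathsf r_k$. Moreover
\[
\ell_{\bar b_k}(v)(t_k)=\tilde b_k-b_k,\qquad \ell_{\bar b_k}(v)(t_{k+1})=\tilde b_{k+1}-b_k+\CO(\ep_k\hat W_k).
\]
Integrating the balance law of Lemma \ref{Lflux} gives \eqref{mb}.

In the same way, the equation for $\phi$ gives
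\[
\Box_{g_{\bar b_k}}\phi=(q^2|A_{\bar b_k}|^2+m^2)z_k+\CO\big(\ep_k(\hat Z_k+\rho_ke_k)+|q|\rho_k\hat W_k\big).
\]
As $\ell^0_b(1)=1$ for every $b$, replacing $\bar b_k$ by $\bar b_{k+1}$ at time $t_{k+1}$ costs only $\CO(W_k\hat Z_k)$. Lemma \ref{Lrec} now gives \eqref{mz}. Equation \eqref{mn} follows from \eqref{mz} and $|\gamma|\lesssim e_k$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Assume $(B_k)$. All sums below run over $j<k$. By \eqref{sums},
\[
\sum\mathsf r_j\lesssim\delta+\delta_0\sum f_j.
\]
The last component of \eqref{mb} can be written as
\begin{equation}\label{mQ}
\tilde Q_{j+1}=(1-T_jq^2\rho_j^2\varkappa)\tilde Q_j+\CO(\mathsf r_j).
\end{equation}
Take absolute values and sum, and then sum \eqref{mn}. With minima and maxima taken over $\CK$, we find
\begin{align*}
(\min\varkappa)\sum T_jq^2\rho_j^2|Q_j|&\le Q_0+C\delta+C\sum\mathsf r_j,\\
|\tilde z_k|^2+2(\min H)\sum T_jm^2\rho_j^2&\le2\max|QG|\sum T_jq^2\rho_j^2|Q_j|+C\delta+C\sum\mathsf r_j.
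\end{align*}
Hence there is a constant $C_\CK$, depending only on $\CK$ and not on $R_0$, such that
\[
|\tilde z_k|^2+\sum f_j\le C_\CK+C\Big(\delta+\delta_0\sum f_j\Big).
\]
We fix $R_0=2\sqrt{C_\CK+2}$. For small $\delta_0$ we obtain
\begin{equation}\label{bounded}
\rho_k\le R_0/2,\qquad \sum(f_j+W_j+\mathsf P_j)\lesssim1,\qquad \sum Z_j^2\lesssim\ep.
\end{equation}

The middle component of \eqref{mb} gives
\[
|\tilde\ba_{j+1}|\le|\tilde\ba_j|+C(|\tilde\ba_j|+\ep)(f_j+W_j+\mathsf P_j)+CZ_j^2.
\]
By \eqref{bounded} and Gronwall's lemma, $|\ba_j|\lesssim\ep$ for $j\le k$. Therefore
\begin{equation}\label{errors}
\sum\mathsf r_j\lesssim\ep.
\end{equation}
The main term of \eqref{mb} is tangent to the level sets of $I$. So $I(\tilde M_j,\tilde Q_j)$ changes by $\CO(\mathsf r_j)$ at each step. By \eqref{mQ}, we also have $-C\ep\le\tilde Q_k\le Q_0+C\ep$. Thus $(M_k,Q_k)$ is within $C\ep$ of $\mathcal D$. By \eqref{top} and \eqref{small}, $\|(u,\psi)\|_{N,t_k}\lesssim\ep$.

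We now make the choices of Lemma \ref{Lstep}. The next step has bounded length, and on it $|\mathfrak c|_t+|\p_tz|_t\lesssim\ep$. We apply Cauchy stability for \eqref{red} around $(U_{b_k},z_k)$, which is an exact solution for $q=m=0$. It shows that the solution extends smoothly up to $t_{k+1}+1$, with $\|(u,\psi)\|_{N,t}\lesssim\ep$. For $\ep_0$ small this implies $(B_{k+1})$. By induction the solution is global and satisfies the bound of the theorem.

It remains to prove convergence. We have $|b_{k+1}-b_k|\lesssim W_k$, so $b_k$ converges by \eqref{bounded}. We also have $W_k\to0$, $Z_k\to0$ and $f_k\to0$. By \eqref{mn}, $\rho_k$ converges. If its limit is zero, then $z_k\to0$. If not, $\sum\mathsf P_k<\infty$ gives $\sum Z_k<\infty$, so $z_k$ converges again. The convergence of $(U,\phi)$ follows from \eqref{st1} and Lemma \ref{Lrec}. Finally $(q^2|Q_\infty|+m^2)|z_\infty|^2=\lim f_k=0$. \qed

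\subsection{Proof of Theorem \ref{T2}}
Constants may now depend on $\lambda$, and $e_k\lesssim q^2$.

\subsubsection{The stable case}
In a fixed neighborhood of $b_0$ we have $\gamma\le-c_1q^2$. As long as the $\bar b_j$ stay there, we sum \eqref{mn} and \eqref{recP}, using $\sum W_j\lesssim1$. This gives
\[
\max|\tilde z_j|^2+\sum f_j\lesssim\delta^2+\ep\max\rho_j^2.
\]
By \eqref{recZ}, $Z_j\lesssim\delta+\ep\max\rho_j$. Hence $\max\rho_j^2+\sum f_j\lesssim\delta^2$. Then \eqref{sums} gives $|b_k-b_0|\lesssim\sum W_j\lesssim\delta$, so the neighborhood is never left. Since $\gamma(\bar b_\infty)<0$, we have $m\ne0$ or $Q_\infty\ne0$. Therefore $z_\infty=0$. This proves (i).

\subsubsection{The dichotomy}
By Lemma \ref{Lstep}, \eqref{recZ} and \eqref{small},
\[
|\rho_{k+1}-\rho_k|\le C_2Z_k,\qquad Z_{k+1}\le\tfrac12Z_k+C\ep^2\rho_k.
\]
Call the solution exceptional if $\rho_k\le4C_2Z_k$ for all $k$. In that case
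\[
\rho_k+Z_k\lesssim(3/4)^k\delta_\phi.
\]
This gives the decay of $\phi$, and $\sum W_k\lesssim\delta$ by \eqref{sums}. Summing \eqref{mz} over all $k$ gives $|\tilde z_0|\lesssim\ep\delta_\phi$. On the background $\nabla^t\phi=-c\,n\phi$, so
\[
\tilde z_0=\ell(\phi_0,\phi_1)+\CO(\ep\delta_\phi).
\]
This proves \eqref{cone}.

Suppose now that $\rho_k>4C_2Z_k$ for some $k$. Then $\rho_{k+1}\ge\frac34\rho_k$ and $4C_2Z_{k+1}<\rho_{k+1}$. So the inequality persists, and $\rho_k>0$ from then on. Since $W_k\to0$, we eventually have $W_k\le\ep|q|$. From that time on, \eqref{recZ} gives
\[
\frac{Z_{k+1}}{\rho_{k+1}}\le\frac23\,\frac{Z_k}{\rho_k}+Cq^2.
\]
Hence $Z_k\lesssim q^2\rho_k$ for large $k$, and \eqref{mz} becomes
\begin{equation}\label{late}
\tilde z_{k+1}=\Big(1+T_kq^2\big(\gamma_\lambda(Q_\infty)+\CO(\ep)\big)\Big)\tilde z_k.
\end{equation}
Choose $c_1<Q_0/2$ so that $\gamma_\lambda\ge c_1$ within distance $c_1$ of $Q_0$. Suppose $Q_\infty>Q_0-c_1$. Then $z_\infty=0$ by Theorem \ref{T1}, whereas \eqref{late} shows that $|\tilde z_k|$ eventually increases. This contradiction proves $Q_\infty\le Q_0-c_1$.

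\subsubsection{The final charge}
We have $\CN'=-2\gamma_\lambda/(\varkappa Q)$, and the parameters stay $C\ep$-close to $\mathcal D$. So by \eqref{mb} and \eqref{mn}, the quantity $|\tilde z_k|^2-\CN(\tilde Q_k)$ changes by $\CO(\mathsf r_k)$ at each step. With \eqref{errors} we get
\begin{equation}\label{area}
|\tilde z_k|^2=\CN(\tilde Q_k)+\CO(\ep).
\end{equation}
In case (a) this holds as long as $\tilde Q_j\ge Q_*/2$. In case (b) it holds for all $k$, because $\CN$ is then smooth across $Q=0$.

In case (a), $\CN$ is negative just below its simple zero $Q_*$, and each step changes $\tilde Q_k$ by $\CO(\ep)$. So \eqref{area} forces $\tilde Q_k\ge Q_*-C\ep$ for all $k$. In particular $Q_\infty>0$, and thus $z_\infty=0$. Then $\CN(Q_\infty)=\CO(\ep)$ and $Q_\infty\le Q_0-c_1$, which gives $|Q_\infty-Q_*|\lesssim\ep$. Since $\gamma_\lambda(Q_*)<0$, \eqref{late} shows that $\rho_k$ decays exponentially, at a rate comparable to $q^2$. The same bound follows for $Z_k$, and for $W_k$ by \eqref{recW}.

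In case (b), $\CN$ is bounded below by a positive constant on $[-C\ep,Q_0-c_1]$. By \eqref{area}, $z_\infty\ne0$, and Theorem \ref{T1} gives $Q_\infty=0$. For large $k$, $\rho_k$ is bounded below, so that $Z_k^2\lesssim\ep\mathsf P_k$. Put $\mathsf G_k=W_k+C_3\mathsf P_k$, with $C_3$ large. Decreasing $c_1$ if necessary, \eqref{mQ}, \eqref{recW} and \eqref{recP} give
\[
|\tilde Q_{k+1}|\le(1-c_1q^2)|\tilde Q_k|+C\ep\mathsf G_k,\qquad \mathsf G_{k+1}\le\tfrac78\mathsf G_k+Cq^2|\tilde Q_k|.
\]
Thus $|\tilde Q_k|+\sqrt\ep\,\mathsf G_k$ contracts by the factor $1-c_1q^2/2$ at each step.

In both cases $W_k$ and $Z_k$ bound the increments of $b_k$ and $z_k$, and $T_k\lesssim1$. The stated rate of convergence follows. \qed

\end{document}
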